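\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\mech}{\text{\sc Mech}}
\newcommand{\opt}{\text{\sc Opt}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{On the communication gap between algorithms\\ and randomized truthful auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  A basic question of algorithmic mechanism design asks how much worse a truthful combinatorial auction can be than an arbitrary algorithm, when both use polynomial communication. The published separations are by small constants, and none of them applies to the expected welfare of randomized mechanisms. We show that the gap can be essentially as large as the known upper bounds allow. For $m$ items and $n$ bidders whose valuations are within a factor $1+\eps$ of single-minded, a trivial protocol has approximation ratio $1+\eps$, while every truthful-in-expectation mechanism with polynomial communication has ratio $\Omega(\min\{n,\,\eps\sqrt m/\log^{3/2}m\})$.
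\end{abstract}

\section{Introduction}

We determine, up to a polylogarithmic factor, the worst-case loss that truthfulness inflicts on randomized combinatorial auctions with polynomial communication. In a combinatorial auction, $m$ items are to be divided among $n$ bidders. Each bidder has a private value for every bundle of items, and the objective is the welfare, the sum of the values of the allocated bundles. The auctioneer faces two difficulties. A valuation may need exponentially many bits to describe, so he can learn only a tiny part of it. And the bidders answer his questions in their own interest, so he needs a \emph{truthful} mechanism, whose payments make honest answers optimal.

Each difficulty on its own is fairly well understood. The VCG mechanism~\cite{Vic61,Cla71,Gro73} makes any optimal algorithm truthful, and many classes of valuations admit good approximation algorithms with little communication. However, VCG payments do not in general make an approximation algorithm truthful. This leads to a question that has been central to the field since the work of Nisan and Ronen~\cite{NR01} and of Nisan and Segal~\cite{NS06}.

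\begin{question*}
  Suppose that a class of valuations admits a good approximation algorithm with polynomial communication. Does it admit a truthful mechanism, possibly randomized, with polynomial communication and a comparable approximation ratio?
\end{question*}

For a long time no gap was known for any class. The first one is due to Assadi, Khandeparkar, Saxena and Weinberg~\cite{AKSW20}. For two XOS bidders, algorithms achieve ratio $4/3$, whereas deterministic truthful mechanisms cannot beat $240/179$. Ron, Thomas, Weinberg and Zhang~\cite{RTWZ24} obtained a gap of $2$ against $1+\sqrt3$ for deterministic mechanisms and three bidders who are subadditive or single-minded, and they asked for super-constant lower bounds with more bidders.

Less is known about randomized mechanisms. The bound of~\cite{AKSW20} extends to universally truthful mechanisms that attain their ratio with probability above $1/2$. We know of no communication separation, by any factor, for the usual measure of expected welfare, or for the larger family of truthful-in-expectation mechanisms. In fact, the standard classes point towards a positive answer. Randomized mechanisms match the algorithmic ratio $O(\sqrt m)$ for general valuations~\cite{LS11,DNS12}, and they come within $O((\log\log m)^3)$ of the optimum for subadditive valuations~\cite{AKS21}.

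We show that the answer is negative. A bidder is \emph{single-minded} if she has some value $w$ for every bundle that contains a certain set $T$, and value $0$ for all other bundles. We call her \emph{$\eps$-single-minded} if her values for the bundles that contain $T$ may vary between $w$ and $(1+\eps)w$. Without incentives there is nothing to do: every bidder announces $T$ and $w$, and the auctioneer obtains ratio $1+\eps$. For $\eps=0$, VCG payments make this protocol truthful.

\begin{theorem*}
  Let $0<\eps\le1$. Every truthful-in-expectation mechanism for $n$ $\eps$-single-minded bidders and $m$ items whose communication is polynomial in $m$ has approximation ratio
  \[
    \Omega\left(\min\left\{n,\ \frac{\eps\sqrt m}{\log^{3/2}m}\right\}\right).
  \]
  Moreover, for constant $\eps,\delta,\gamma>0$ and $2\le n\le m^{1/2-\gamma}$, approximation ratio $(1-\delta)n$ requires $2^{\Omega(m/(n\log n)^2)}$ bits of communication.
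\end{theorem*}

Section~\ref{sec:lb} contains the proof. For arbitrary valuations, a second-price auction of the grand bundle has ratio $n$, and the universally truthful mechanism of Dobzinski, Nisan and Schapira~\cite{DNS12} has ratio $O(\sqrt m)$. So no class of valuations has a gap larger than $\min\{n,O(\sqrt m)\}$, and for constant $\eps$ the theorem is tight up to the factor $\log^{3/2}m$. In terms of the number of bidders, the supremum of the gap over all classes is exactly $n$. A lower bound linear in $n$ holds even for approximately truthful mechanisms, for every fixed tolerance smaller than the one that the trivial protocol achieves (Theorems~\ref{thm:main} and~\ref{thm:upper}).

Our instances resemble those in the lower bound of Christodoulou, Koutsoupias and Kov\'acs for truthful scheduling~\cite{CKK21}, parts of which originate in~\cite{CKK20}. Their key idea is that a lower bound that grows with $n$ does not require understanding mechanisms for $n$ players. They group the tasks into clusters and let only two players compete for each cluster. When everything outside one cluster is fixed, what remains is a two-player problem, called a slice, to which a known two-player theorem applies. Small perturbations and a probabilistic argument then tie the slices together. We borrow the notion of a slice, with items in place of tasks, and with clusters between all pairs of players as in~\cite{CKK23}. Their two-player theorem is a characterization of deterministic mechanisms. Ours is the communication lower bound for set disjointness, which holds for randomized protocols. It implies that two given bidders almost never both receive their top value $(1+\eps)w$.

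By itself this costs only a factor $1+\eps$. The second ingredient uses truthfulness to turn it into a factor $n$. We arrange the valuations of a bidder in a chain, so that the set $T$ of each valuation has top value for the previous one. If the mechanism gives a bidder positive value but not her top value, then it must charge her more than her predecessor in the chain, or serve her less often, since otherwise the predecessor would imitate her. Neither can go on for long. Amplifying a small gap along a nested sequence of valuations is an idea of Dughmi and Vondr\'ak~\cite{DV11}, who built on the work of Dobzinski~\cite{Dob11} to obtain lower bounds for value queries. In the communication model the mechanism may ask a bidder anything, so the next set of the chain must be hidden even from the bidder herself. The clusters achieve this by splitting its description between her and her competitors.

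By the upper bounds quoted above, a polynomial gap for randomized mechanisms cannot occur for submodular, XOS, subadditive or general valuations. Our result does not decide whether the first three of these classes admit universally truthful mechanisms with a constant ratio. It also leaves open the exact dependence on $\eps$. The gap is polynomial for $\eps\ge m^{-1/2+\gamma}$, and it is at most a constant for $\eps\le 1/m$ (Theorem~\ref{thm:upper}).

\subsection{Further related work}

Single-minded bidders were introduced by Lehmann, O'Callaghan and Shoham~\cite{LOS02}. Roughgarden, Talgam-Cohen and Vondr\'ak~\cite{RTV17} studied welfare maximization for valuations that are pointwise close to a tractable class. Nisan~\cite{Nis02} and Nisan and Segal~\cite{NS06} proved the basic communication lower bounds for general valuations, and we use their device of encoding set intersection by complementary bundles. Qiu, Weinberg and Zhang~\cite{QWZ25} studied communication when succinct bidders are added to a standard class.

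The separations of~\cite{AKSW20,RTWZ24} rest on Dobzinski's taxation complexity~\cite{Dob16}, which counts the menus that a mechanism can offer to a bidder; see also~\cite{BMW18}. Our proof does not use this framework. Stronger separations are known when honest play must be dominant even against opponents whose messages are consistent with no valuation~\cite{RST21,DRV22,Qiu26}. We assume only the standard, weaker notion of truthfulness.

Polynomial gaps are known in other settings. Papadimitriou, Schapira and Singer~\cite{PSS08} proved one for deterministic mechanisms for combinatorial public projects. For auctions with submodular bidders there are such gaps, also for randomized mechanisms, with respect to value queries and to running time~\cite{Dob11,DV11,DV12}. These do not extend to communication, as the mechanisms of~\cite{AKS21} show. On the positive side, Lavi and Swamy~\cite{LS11} turn algorithms that certify an integrality gap into truthful-in-expectation mechanisms, and Dughmi and Roughgarden~\cite{DR10} do the same for fully polynomial approximation schemes for packing problems. Our theorem rules out a transformation of this kind for general protocols, even for those with ratio $1+m^{-1/4}$.

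Finally, the scheduling problem of~\cite{CKK21} has since been settled for deterministic mechanisms~\cite{CKK23}, and lower bounds linear in the number of machines are now known for truthful-in-expectation mechanisms as well~\cite{ACK26,Li26,WXZ26}. Those bounds hold with unlimited communication, a regime in which the auction problem is solved by VCG.

\section{Preliminaries}
\label{sec:preliminaries}

There is a set $M$ of $m$ items and there are $n\ge2$ bidders. A \emph{valuation} is a monotone function $v_i:2^M\to\R_{\ge0}$ with $v_i(\emptyset)=0$. An \emph{allocation} is a tuple $(S_1,\ldots,S_n)$ of disjoint bundles, and its welfare is $\sum_i v_i(S_i)$. We write $\opt(v)$ for the maximum welfare of a profile $v=(v_1,\ldots,v_n)$. Throughout, $0<\eps\le1$ and $\log$ is the binary logarithm.

\begin{definition}[$\eps$-single-minded valuations]
  A valuation $v_i$ is \emph{$\eps$-single-minded} if there is a set $T\subseteq M$, its \emph{core}, such that $v_i(S)=0$ when $S\not\supseteq T$, and $v_i(S)\le(1+\eps)v_i(T)$ when $S\supseteq T$. The number $v_i(T)$ is its \emph{weight}. The zero valuation belongs to the class, and we take its core to be empty.
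\end{definition}

Equivalently, $u\le v_i\le(1+\eps)u$ for some single-minded valuation $u$. From now on all valuations are $\eps$-single-minded. The lower bounds then hold for every larger class too.

\subsection{Mechanism design setting}

A mechanism $(A,P)$ has the following two components.

\paragraph{An allocation protocol:} Bidder $i$ knows only $v_i$. The bidders and the auctioneer write bits on a blackboard, in any number of rounds, with access to public random coins and with unlimited computational power. The transcript and the coins determine an allocation. We denote by $A_i(v)$ the random bundle of bidder $i$. The \emph{communication} of the mechanism is the maximum, over all profiles, of the expected number of bits written. Private coins add nothing, since making them public changes neither the communication nor the distribution of the allocation.

\paragraph{A payment rule:} The real number $P_i(v)$ is the expected payment of bidder $i$. The protocol is not required to compute it, and it may be negative.

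\medskip

Let $\mech(v)=\sum_i\E[v_i(A_i(v))]$. The mechanism has \emph{approximation ratio} at most $\rho$ if $\opt(v)\le\rho\,\mech(v)$ for every profile $v$. In upper bounds we make the usual assumption that a single value can be written with polynomially many bits. The lower bound uses only the values $0$, $1$ and $1+\eps$.

\begin{definition}[Truthfulness]\label{def:truthful}
  Let $\kappa\ge0$. A mechanism is \emph{$\kappa$-truthful} if for every profile $v$, every bidder $i$ and every valuation $v_i'$,
  \[
    \E[v_i(A_i(v))]-P_i(v)\ \ge\ \frac{\E[v_i(A_i(v_i',v_{-i}))]}{1+\kappa}-P_i(v_i',v_{-i}).
  \]
  It is \emph{truthful in expectation} if it is $0$-truthful.
\end{definition}

The parameter $\kappa$ discounts the value that a bidder obtains by lying. It adds almost nothing to the proof, and the reader may set $\kappa=0$ throughout.

\subsection{Normalized payments}

We do not assume individual rationality. It comes for free, by a standard argument.

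\begin{lemma}\label{lem:normal}
  The payments of a $\kappa$-truthful mechanism can be changed so that it remains $\kappa$-truthful and $0\le P_i(v)\le\E[v_i(A_i(v))]$ for all $i$ and $v$.
\end{lemma}
\begin{proof}
  Subtract $P_i(0,v_{-i})$ from $P_i(v)$. This shifts both sides of the inequality of Definition~\ref{def:truthful} by the same amount, and now the zero valuation pays $0$. The inequality for true valuation $0$ and report $v_i$ gives $P_i(v)\ge0$. The inequality for true valuation $v_i$ and report $0$ gives $\E[v_i(A_i(v))]-P_i(v)\ge0$.
\end{proof}

We assume from now on that payments are normalized in this way. A \emph{universally truthful} mechanism is a probability distribution over deterministic truthful mechanisms. Normalizing each of them and averaging the payments shows that it is truthful in expectation, so our lower bounds apply to it.

\subsection{The two-player theorem}

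The only external result that the lower bound needs is the following.

\begin{theorem}[Unique disjointness~\cite{KS92,Raz92}]\label{thm:disj}
  There is a constant $c>0$ such that the following holds for every $k\ge1$. Alice holds $Y\subseteq[k]$ and Bob holds $Y'\subseteq[k]$, with the promise that $|Y\cap Y'|\le1$. Every public-coin protocol that decides whether $Y\cap Y'=\emptyset$, with error probability at most $1/3$ on each such input, exchanges at least $ck$ bits in the worst case.
\end{theorem}

The letter $c$ always denotes this constant.

\section{Lower Bound}
\label{sec:lb}

Sections~\ref{sec:construction} and~\ref{sec:definitions} define a random instance and state the Main Lemma. After an outline in Section~\ref{sec:outline}, we prove its ingredients in Sections~\ref{sec:general}--\ref{sec:chain}. Section~\ref{sec:ratio} combines them, derives the theorem of the introduction, and shows in which respects it is tight.

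\subsection{The construction}
\label{sec:construction}

The construction has two integer parameters $L,b\ge2$. Each bidder $i$ owns $L$ \emph{slots} $(i,1),\ldots,(i,L)$. Every two slots of different bidders are joined by a \emph{cluster} $e$, which consists of the $2b$ items
\[
  (e,r,x),\qquad r\in[b],\ x\in\{0,1\}.
\]
These two bidders are the \emph{owners} of $e$. No other bidder will have any use for its items. Let $E(i,p)$ be the set of the $(n-1)L$ clusters at slot $(i,p)$. For a fixed $i$, the sets $E(i,1),\ldots,E(i,L)$ are nonempty and pairwise disjoint.

Each bidder $i$ also has a \emph{dummy item} $d_i$, which serves only to keep her core nonempty. The total number of items is $n+bn(n-1)L^2\le bn^2L^2$. If $m$ is larger, the valuations ignore the additional items.

A \emph{label} is a string $z\in\{0,1\}^b$. It describes a way to split a cluster $e$ between its owners $i<j$, into the two halves
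\[
  H_{i,e}(z)=\{(e,r,z_r):r\in[b]\}\qquad\text{and}\qquad H_{j,e}(z)=\{(e,r,1-z_r):r\in[b]\}.
\]
Let $k=2^{b-2}$. For every cluster $e$, its owners $i$ and $j$ have \emph{lists} $X_{i,e}$ and $X_{j,e}$. These are sets of $k$ labels each, with exactly one label in common. The common label $z_e$ is the \emph{key} of the cluster.

\begin{definition}[The chain of a bidder]\label{def:chain}
  Fix the lists of all clusters. For $\ell\in[L+1]$ let
  \[
    T_i^\ell=\{d_i\}\cup\bigcup_{p<\ell}\ \bigcup_{e\in E(i,p)}H_{i,e}(z_e).
  \]
  A bundle $S$ \emph{fills} slot $(i,p)$ if for every $e\in E(i,p)$ there is a label $z\in X_{i,e}$ with $H_{i,e}(z)\subseteq S$. For $\ell\in[L]$, the valuation of bidder $i$ at \emph{level} $\ell$ is
  \[
    v_i^\ell(S)=
    \begin{cases}
      0 & \text{if } S\not\supseteq T_i^\ell,\\
      1 & \text{if } S\supseteq T_i^\ell \text{ and $S$ does not fill slot $(i,\ell)$},\\
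      1+\eps & \text{if } S\supseteq T_i^\ell \text{ and $S$ fills slot $(i,\ell)$}.
    \end{cases}
  \]
  A bidder \emph{wins the bonus} if she receives a bundle of value $1+\eps$.
\end{definition}

Thus a bidder at level $\ell$ knows the keys of her first $\ell-1$ slots, and she insists on the corresponding halves. For slot $\ell$ she knows only her own lists. Figure~\ref{fig:chain} shows two consecutive valuations of a chain.

\begin{figure}[ht]
  \[
    \begin{array}{c|ccc}
      & T_i^{\ell-1} & T_i^{\ell} & T_i^{\ell+1}\\[2pt] \hline
      v_i^{\ell-1} & 1 & 1+\eps & 1+\eps\\[2pt]
      v_i^{\ell} & 0 & 1 & 1+\eps
    \end{array}
  \]
  \caption{\small Two consecutive valuations of bidder $i$, evaluated on three nested bundles. Every bundle with positive value at level $\ell$ has top value at level $\ell-1$.}
  \label{fig:chain}
\end{figure}

\subsection{Definitions}
\label{sec:definitions}

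Fix $0\le\kappa<\eps$ and $0<\delta<1$. The other parameters, apart from $b$, are determined as follows.
\begin{itemize}
\item $\lambda=(1+\eps)/(1+\kappa)$ and $\theta=\lambda-1=(\eps-\kappa)/(1+\kappa)$, so that $0<\theta\le\eps$.
\item $\eta=\delta\theta/4$, the growth rate of the distribution of levels.
\item $L=\lceil 2\ln(n+1)/\eta\rceil$, the length of a chain.
\item $\rho=(1-\delta)(1-\kappa/\eps)\,n$, the approximation ratio that we want to exclude.
\end{itemize}
We use the geometrically increasing probability distribution
\[
  \pi_\ell=\frac{\eta(1+\eta)^{\ell-1}}{(1+\eta)^L-1},\qquad \ell\in[L].
\]
Since $\ln(1+\eta)\ge\eta/2$, we have $(1+\eta)^L\ge n+1$. Hence
\begin{equation}\label{eq:pi}
  \pi_1\le\frac{\eta}{n}\qquad\text{and}\qquad \pi_{\ell}=(1+\eta)\pi_{\ell-1}\quad\text{for }2\le\ell\le L.
\end{equation}

\begin{definition}[Random instance]\label{def:random}
  For every cluster, draw its two lists uniformly among the ordered pairs of $k$-sets of labels with exactly one common element. For every bidder $i$, draw a level $\ell_i$ from $\pi$. All these choices are independent. The \emph{random instance} is the profile $v=(v_1^{\ell_1},\ldots,v_n^{\ell_n})$.
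\end{definition}

The next definition is our counterpart of the slices of~\cite{CKK21}.

\begin{definition}[Slice]\label{def:slice}
  Fix all levels and two bidders $i\ne j$, and let $e$ be the cluster that joins the slots $(i,\ell_i)$ and $(j,\ell_j)$. Fix also the lists of all clusters other than $e$. The corresponding \emph{$(i,j)$-slice} is the family of profiles obtained from Definition~\ref{def:chain} when $X_{i,e}$ and $X_{j,e}$ range over all $k$-sets of labels.
\end{definition}

In a slice the two lists of $e$ need not intersect. Lemma~\ref{lem:slice} below shows that the profiles are nevertheless well defined.

\begin{lemma}[Main Lemma]\label{lem:main}
  Let $b\ge2$ and $m\ge bn^2L^2$. For every $\kappa$-truthful mechanism with communication $C$, one of the following holds:
  \begin{itemize}
  \item[(i)] $C+2>c\,\delta\,2^b/(144n^2)$;
  \item[(ii)] the random instance satisfies $\rho\cdot\E[\mech(v)]<\E[\opt(v)]$.
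  \end{itemize}
\end{lemma}

\subsection{Outline}
\label{sec:outline}

In every realization of the random instance, all $n$ bidders can win the bonus together (Lemma~\ref{lem:structure}). The Main Lemma follows by comparing this with two facts about the mechanism.
\begin{description}
\item[Fact a.] If the communication is small, the expected number of bidders who win the bonus is at most slightly more than $1$ (Corollary~\ref{cor:winners}). Two bidders can both win it only if the protocol finds the key of the cluster between their current slots. Inside a slice, this is the disjointness problem. Truthfulness plays no role here.
\item[Fact b.] If the mechanism is truthful, almost all of the expected welfare comes from bidders who win the bonus (Lemma~\ref{lem:chain}). We prove this for one bidder at a time, by adding up her incentive constraints along the chain. Communication plays no role here.
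\end{description}
Fact b needs the level of a bidder to be independent of the levels of the others. Fact a must therefore hold for every combination of levels, which is why every pair of slots of different bidders gets its own cluster. Nothing constrains a bidder at level $1$, so this level must have probability well below $1/n$. With uniformly distributed levels, this would take more than $n$ levels and about $n^4$ clusters. The geometric distribution needs only $O(\log n)$ levels for constant $\eta$, and this gives the tight exponent $1/2$.

\subsection{General lemmas}
\label{sec:general}

The two lemmas of this subsection concern only the instances.

\begin{lemma}\label{lem:structure}
  For every realization of the random instance, every bidder $i$ and every $\ell\in[L]$:
  \begin{itemize}
  \item[(a)] $v_i^\ell$ is $\eps$-single-minded, with core $T_i^\ell$ and weight $1$;
  \item[(b)] $v_i^\ell(S)=1+\eps$ for every $S\supseteq T_i^{\ell+1}$.
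  \end{itemize}
  Furthermore, $\opt(v)=(1+\eps)n$.
\end{lemma}
\begin{proof}
  Containing $T_i^\ell$ and filling a slot are both preserved when items are added, so $v_i^\ell$ is monotone. It vanishes on the empty set because $d_i\in T_i^\ell$. The set $T_i^\ell$ has no item in the clusters of $E(i,\ell)$, so its value is $1$. This proves (a).

  A bundle $S\supseteq T_i^{\ell+1}$ contains $T_i^\ell$, and it contains $H_{i,e}(z_e)$ for every $e\in E(i,\ell)$. Since $z_e\in X_{i,e}$, it fills slot $(i,\ell)$. This proves (b).

  The two halves of a cluster that correspond to its key are disjoint, so $(T_1^{L+1},\ldots,T_n^{L+1})$ is an allocation. By (b) it gives every bidder her maximum value $1+\eps$, whatever her level is.
\end{proof}

\begin{lemma}\label{lem:slice}
  Consider an $(i,j)$-slice with free cluster $e$. All its profiles are well defined and $\eps$-single-minded. The valuation of $i$ is a function of $X_{i,e}$ alone, the valuation of $j$ is a function of $X_{j,e}$ alone, and the other valuations are constant. If both $i$ and $j$ win the bonus in some allocation, then $X_{i,e}\cap X_{j,e}\ne\emptyset$.
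\end{lemma}
\begin{proof}
  The valuation of a bidder $h$ is determined by the keys of the clusters in $E(h,p)$ for $p<\ell_h$, and by her own lists for the clusters in $E(h,\ell_h)$. The cluster $e$ belongs to $E(i,\ell_i)$ and $E(j,\ell_j)$, and to no other set $E(h,p)$. So no valuation of the profile refers to the key of $e$, only that of $i$ refers to $X_{i,e}$, and only that of $j$ refers to $X_{j,e}$. The proof of Lemma~\ref{lem:structure}(a) applies without change.

  If both bidders win the bonus, their disjoint bundles contain $H_{i,e}(z)$ and $H_{j,e}(z')$ for some $z\in X_{i,e}$ and $z'\in X_{j,e}$. If $z_r\ne z'_r$ for some $r$, these two halves contain the same one of the items $(e,r,0)$ and $(e,r,1)$, which is impossible. Hence $z=z'$.
\end{proof}

\subsection{Two bidders rarely win the bonus together}
\label{sec:pairs}

We now apply the two-player theorem to a slice.

\begin{lemma}\label{lem:pair}
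  Consider an allocation protocol with communication $C$, and two bidders $i\ne j$. On the random instance, the probability that both win the bonus is at most $72(C+2)/(c\,2^b)$.
\end{lemma}
\begin{proof}
  Condition on all levels and on the lists of all clusters except the cluster $e$ that joins $(i,\ell_i)$ and $(j,\ell_j)$. This selects an $(i,j)$-slice. By independence, $(X_{i,e},X_{j,e})$ is still uniform among the pairs of $k$-sets with exactly one common label. Let $s$ be the conditional probability, over these two lists and the coins of the protocol, that both bidders win the bonus. It suffices to bound $s$, and we may assume that $s>0$.

  We build a protocol for unique disjointness, in which the fixed data of the slice are known to both players. Given $Y,Y'\subseteq[k]$, Alice and Bob pad their sets to
  \[
    \hat Y=Y\cup\{k+1,\ldots,2k-|Y|\},\qquad \hat Y'=Y'\cup\{2k+1,\ldots,3k-|Y'|\}.
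  \]
  These are $k$-subsets of $[3k]$ with $\hat Y\cap\hat Y'=Y\cap Y'$.

  In one \emph{trial}, they use the public coins to draw a uniformly random injection $\sigma:[3k]\to\{0,1\}^b$, which is possible because $2^b=4k$. They set $X_{i,e}=\sigma(\hat Y)$ and $X_{j,e}=\sigma(\hat Y')$, and they run the allocation protocol on the resulting profile. By Lemma~\ref{lem:slice}, Alice can play bidder $i$, Bob can play bidder $j$, and both can compute the messages of the other bidders and of the auctioneer. At the end, each sends one bit that says whether his or her bidder won the bonus. The trial \emph{succeeds} if both did. The profile is $\eps$-single-minded whether or not the sets intersect, so a trial uses at most $C+2$ bits in expectation.

  If $Y\cap Y'=\emptyset$, the lists are disjoint, and by Lemma~\ref{lem:slice} the trial never succeeds. If $|Y\cap Y'|=1$, the pair of lists is uniform among the pairs of $k$-sets with exactly one common label, and the trial succeeds with probability $s$.

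  Alice and Bob run $R=\lceil2/s\rceil\le3/s$ independent trials and answer ``intersecting'' if and only if one of them succeeds. If the number of bits is about to exceed $6R(C+2)$, they stop and answer ``disjoint''. By Markov's inequality this happens with probability at most $1/6$. They never err on disjoint inputs, and on intersecting inputs they err with probability at most $(1-s)^R+1/6\le \exp(-2)+1/6<1/3$. Theorem~\ref{thm:disj} gives
  \[
    c\,2^{b-2}=ck\le6R(C+2)\le\frac{18(C+2)}{s},
  \]
  which is the required bound on $s$.
\end{proof}

\begin{corollary}\label{cor:winners}
  Let $N$ be the number of bidders who win the bonus on the random instance. If $C+2\le c\,\delta\,2^b/(144n^2)$, then $\E[N]\le1+\delta/4$.
\end{corollary}
\begin{proof}
  Every nonnegative integer $N$ satisfies $N\le1+\binom N2$, and $\binom N2$ counts the pairs of bidders who both win the bonus. By Lemma~\ref{lem:pair},
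  \[
    \E[N]\le1+\frac{n^2}{2}\cdot\frac{72(C+2)}{c\,2^b}\le1+\frac\delta4.\qedhere
  \]
\end{proof}

\subsection{The welfare comes from the winners of the bonus}
\label{sec:chain}

In this subsection we fix a $\kappa$-truthful mechanism, a bidder $i$, the lists of all clusters, and the levels of all bidders other than $i$. This determines $v_{-i}$ and the whole chain $v_i^1,\ldots,v_i^L$. Note that $v_{-i}$ does not depend on the level of $i$. For the profile $(v_i^\ell,v_{-i})$ we write
\begin{itemize}
\item $W_\ell$ for the expected value of bidder $i$,
\item $U_\ell=W_\ell-P_i(v_i^\ell,v_{-i})$ for her expected utility,
\item $\beta_\ell$ for the probability that she wins the bonus.
\end{itemize}
Here the randomness is that of the mechanism only. By Lemma~\ref{lem:normal},
\begin{equation}\label{eq:bounds}
  0\le U_\ell\le W_\ell\le1+\eps\le2.
\end{equation}

The first lemma is the incentive constraint between two consecutive levels. For $\kappa=0$, its right-hand side is $\eps$ times the probability that the bidder at level $\ell$ receives value exactly $1$.

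\begin{lemma}\label{lem:step}
  For $2\le\ell\le L$ we have $U_{\ell-1}-U_\ell\ge\theta W_\ell-\lambda\eps\beta_\ell$.
\end{lemma}
\begin{proof}
  Let $S=A_i(v_i^\ell,v_{-i})$. By the definition of $v_i^\ell$ we have $W_\ell=\Pr[S\supseteq T_i^\ell]+\eps\beta_\ell$. By Lemma~\ref{lem:structure}(b), $v_i^{\ell-1}(S)=1+\eps$ whenever $S\supseteq T_i^\ell$. Therefore
  \[
    \E[v_i^{\ell-1}(S)]\ge(1+\eps)(W_\ell-\eps\beta_\ell).
  \]
  Apply Definition~\ref{def:truthful} with true valuation $v_i^{\ell-1}$ and report $v_i^\ell$. This report pays $W_\ell-U_\ell$, so
  \[
    U_{\ell-1}\ge\lambda(W_\ell-\eps\beta_\ell)-(W_\ell-U_\ell)=U_\ell+\theta W_\ell-\lambda\eps\beta_\ell.\qedhere
  \]
\end{proof}

\begin{remark}
  A bidder at level $\ell-1$ does not know the keys that define $v_i^\ell$. This is irrelevant to Definition~\ref{def:truthful}, which quantifies over all reports for each fixed $v_{-i}$. It is the reason, however, that the argument says nothing about Bayesian incentive compatibility.
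\end{remark}

Next we average over the level of the bidder. Let $\overline W=\sum_{\ell=1}^L\pi_\ell W_\ell$ and $\overline\beta=\sum_{\ell=1}^L\pi_\ell\beta_\ell$.

\begin{lemma}\label{lem:chain}
  The averages satisfy
  \[
    \overline W\le\frac{1+\eps}{(1-\delta/4)(1-\kappa/\eps)}\left(\overline\beta+\frac{\delta}{2n}\right).
  \]
\end{lemma}
\begin{proof}
  We estimate $D=\sum_{\ell=2}^L\pi_\ell(U_{\ell-1}-U_\ell)$ from both sides. By Lemma~\ref{lem:step},
  \[
    D\ge\theta\,(\overline W-\pi_1W_1)-\lambda\eps\overline\beta.
  \]
  By~\eqref{eq:pi} and~\eqref{eq:bounds},
  \begin{align*}
    D&=(1+\eta)\sum_{\ell=1}^{L-1}\pi_\ell U_\ell-\sum_{\ell=2}^{L}\pi_\ell U_\ell\\
     &\le\pi_1U_1+\eta\sum_{\ell=1}^{L}\pi_\ell U_\ell && \text{(since $U_L\ge0$)}\\
     &\le\pi_1W_1+\eta\overline W && \text{(since $U_\ell\le W_\ell$)}.
  \end{align*}
  Together with $1+\theta=\lambda$, the two estimates give
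  \[
    (\theta-\eta)\overline W\le\lambda\eps\overline\beta+\lambda\pi_1W_1.
  \]
  We have $\theta-\eta=(1-\delta/4)\theta$ and $\pi_1W_1\le2\eta/n=\delta\theta/(2n)\le\eps\delta/(2n)$. Hence
  \[
    (1-\delta/4)\,\overline W\le\frac{\lambda\eps}{\theta}\left(\overline\beta+\frac{\delta}{2n}\right).
  \]
  It remains to observe that $\lambda\eps/\theta=(1+\eps)\eps/(\eps-\kappa)=(1+\eps)/(1-\kappa/\eps)$.
\end{proof}

\subsection{Lower bound on the approximation ratio}
\label{sec:ratio}

\begin{proof}[Proof of the Main Lemma (Lemma~\ref{lem:main})]
  Suppose that (i) fails. By Corollary~\ref{cor:winners}, the number $N$ of bidders who win the bonus satisfies $\E[N]\le1+\delta/4$.

  The level of bidder $i$ is independent of the lists and of the other levels. So, conditioned on these, $\overline W$ is her expected value on the random instance and $\overline\beta$ is her probability of winning the bonus. Take expectations in Lemma~\ref{lem:chain} and sum over the $n$ bidders to get
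  \[
    \E[\mech(v)]\le\frac{(1+\eps)(\E[N]+\delta/2)}{(1-\delta/4)(1-\kappa/\eps)}
    \le\frac{1+\eps}{1-\kappa/\eps}\cdot\frac{1+3\delta/4}{1-\delta/4}.
  \]
  Since $(1-\delta)(1+3\delta/4)<1-\delta/4$, this gives $\rho\cdot\E[\mech(v)]<(1+\eps)n$. By Lemma~\ref{lem:structure}, the right-hand side equals $\opt(v)$ for every realization, so (ii) holds.
\end{proof}

\begin{theorem}\label{thm:main}
  Let $n\ge2$, $0\le\kappa<\eps\le1$ and $0<\delta<1$. Let
  \[
    L=\left\lceil\frac{8(1+\kappa)\ln(n+1)}{\delta(\eps-\kappa)}\right\rceil
  \]
  and $m\ge2n^2L^2$. Every $\kappa$-truthful mechanism for $n$ $\eps$-single-minded bidders and $m$ items with approximation ratio at most $(1-\delta)(1-\kappa/\eps)\,n$ has communication at least
  \[
    \frac{c\,\delta}{288\,n^2}\cdot2^{m/(nL)^2}-2.
  \]
\end{theorem}
\begin{proof}
  This is the value of $L$ from Section~\ref{sec:definitions}. Apply the Main Lemma with $b=\lfloor m/(nL)^2\rfloor\ge2$. The approximation guarantee excludes (ii), so (i) holds. The bound follows from $2^b\ge\frac12\cdot2^{m/(nL)^2}$.
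\end{proof}

Take $\kappa=0$ and constant $\eps$ and $\delta$, so that $L=\Theta(\log n)$. For $n\le m^{1/2-\gamma}$, the exponent $m/(nL)^2$ grows polynomially in $m$ and absorbs the factor $1/n^2$. This proves the second statement of the theorem in the introduction. The first statement is the next corollary.

\begin{corollary}\label{cor:poly}
  Let $a\ge1$ be a constant. Every truthful-in-expectation mechanism for $n$ $\eps$-single-minded bidders and $m$ items with communication at most $m^a$ has approximation ratio $\Omega(\min\{n,\ \eps\sqrt m/\log^{3/2}m\})$. The hidden constant depends only on $a$.
\end{corollary}
\begin{proof}
  Every approximation ratio is at least $1$. So we may assume that $m$ is large in terms of $a$, and that
  \[
    n'=\min\left\{n,\ \left\lfloor\frac{\eps\sqrt m}{17\sqrt{a+2}\,\log^{3/2}m}\right\rfloor\right\}
  \]
  is at least $2$. Giving the zero valuation to all but $n'$ bidders yields a truthful-in-expectation mechanism for $n'$ bidders, with no larger communication or approximation ratio.

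  Consider Theorem~\ref{thm:main} for $n'$ bidders with $\kappa=0$ and $\delta=1/2$. Since $n'\le\sqrt m$, we have $L=\lceil16\ln(n'+1)/\eps\rceil\le17(\log m)/\eps$, and hence $m/(n'L)^2\ge(a+2)\log m\ge2$. If the ratio were at most $n'/2$, the communication would be at least $(c/576)\,m^{a+1}-2$, which exceeds $m^a$ for large $m$. So the ratio is larger than $n'/2$.
\end{proof}

We close with upper bounds. Parts (a) and (b) complete the separation and show that the factor $n$ and the condition $\kappa<\eps$ in Theorem~\ref{thm:main} are best possible. Part (c) shows that some dependence on $\eps$ in Corollary~\ref{cor:poly} is necessary.

\begin{theorem}\label{thm:upper}
  For $\eps$-single-minded bidders, each of the following can be implemented in one round, in which every bidder sends at most $m$ bits and one value:
  \begin{itemize}
  \item[(a)] a deterministic $\eps$-truthful mechanism with approximation ratio at most $1+\eps$;
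  \item[(b)] a deterministic truthful mechanism with approximation ratio at most $n$;
  \item[(c)] a truthful-in-expectation mechanism with approximation ratio at most $(1+\eps)^{m+1}$, which is at most $4$ when $\eps\le1/m$.
  \end{itemize}
\end{theorem}
\begin{proof}
  (a) Bidder $i$ sends her core $T_i$ and her weight $w_i$. Let $u_i$ be the single-minded valuation with this core and weight, so that $u_i\le v_i\le(1+\eps)u_i$. Run VCG on the profile $u$. The welfare is at least $\opt(u)\ge\opt(v)/(1+\eps)$. Suppose that bidder $i$ gets $S$ at price $p$ when she is honest, and $S'$ at price $p'$ for another report. Since VCG is truthful with respect to $u_i$,
  \[
    v_i(S)-p\ \ge\ u_i(S)-p\ \ge\ u_i(S')-p'\ \ge\ \frac{v_i(S')}{1+\eps}-p'.
  \]

  (b) Sell $M$ as a single bundle in a second-price auction. The welfare is $\max_iv_i(M)\ge\opt(v)/n$.

  (c) With every allocation $(S_1,\ldots,S_n)$ associate the lottery in which bidder $i$ gets $S_i$ with probability $(1+\eps)^{-|S_i|}$ and nothing otherwise. This set of lotteries does not depend on the reports. Selecting the one with maximum expected welfare and charging VCG payments is therefore truthful in expectation.

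  The expected value $(1+\eps)^{-|S_i|}v_i(S_i)$ of bidder $i$ is $0$ if $S_i\not\supseteq T_i$. It equals $(1+\eps)^{-|T_i|}w_i$ if $S_i=T_i$, and it is at most this much if $S_i\supsetneq T_i$. So the maximum, for all bidders or for any subset of them, is attained with every $S_i\in\{\emptyset,T_i\}$. Both an optimal lottery and the payments can thus be computed from the cores and the weights. The expected welfare is at least $(1+\eps)^{-m}\opt(u)\ge(1+\eps)^{-m-1}\opt(v)$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ACK26} G.~Anastasiadis, G.~Christodoulou, E.~Koutsoupias, A.~Kov\'acs, and C.~Schecker. Tight bounds for fractional and randomized truthful scheduling. arXiv:2611.06642, 2026.

\bibitem{AKS21} S.~Assadi, T.~Kesselheim, and S.~Singla. Improved truthful mechanisms for subadditive combinatorial auctions: Breaking the logarithmic barrier. In \emph{SODA}, 2021.

\bibitem{AKSW20} S.~Assadi, H.~Khandeparkar, R.~R. Saxena, and S.~M. Weinberg. Separating the communication complexity of truthful and non-truthful combinatorial auctions. In \emph{STOC}, 2020. arXiv:2011.07414.

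\bibitem{BMW18} M.~Braverman, J.~Mao, and S.~M. Weinberg. On simultaneous two-player combinatorial auctions. In \emph{SODA}, 2018.

\bibitem{CKK20} G.~Christodoulou, E.~Koutsoupias, and A.~Kov\'acs. On the Nisan-Ronen conjecture for submodular valuations. In \emph{STOC}, 2020.

\bibitem{CKK21} G.~Christodoulou, E.~Koutsoupias, and A.~Kov\'acs. On the Nisan-Ronen conjecture. In \emph{FOCS}, 2021. arXiv:2011.14434.

\bibitem{CKK23} G.~Christodoulou, E.~Koutsoupias, and A.~Kov\'acs. A proof of the Nisan-Ronen conjecture. In \emph{STOC}, 2023.

\bibitem{Cla71} E.~H. Clarke. Multipart pricing of public goods. \emph{Public Choice}, 11, 1971.

\bibitem{Dob11} S.~Dobzinski. An impossibility result for truthful combinatorial auctions with submodular valuations. In \emph{STOC}, 2011.

\bibitem{Dob16} S.~Dobzinski. Computational efficiency requires simple taxation. In \emph{FOCS}, 2016.

\bibitem{DNS12} S.~Dobzinski, N.~Nisan, and M.~Schapira. Truthful randomized mechanisms for combinatorial auctions. \emph{Journal of Computer and System Sciences}, 78(1), 2012.

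\bibitem{DRV22} S.~Dobzinski, S.~Ron, and J.~Vondr\'ak. On the hardness of dominant strategy mechanism design. In \emph{STOC}, 2022.

\bibitem{DV12} S.~Dobzinski and J.~Vondr\'ak. The computational complexity of truthfulness in combinatorial auctions. In \emph{EC}, 2012.

\bibitem{DR10} S.~Dughmi and T.~Roughgarden. Black-box randomized reductions in algorithmic mechanism design. In \emph{FOCS}, 2010.

\bibitem{DV11} S.~Dughmi and J.~Vondr\'ak. Limitations of randomized mechanisms for combinatorial auctions. In \emph{FOCS}, 2011.

\bibitem{Gro73} T.~Groves. Incentives in teams. \emph{Econometrica}, 41(4), 1973.

\bibitem{KS92} B.~Kalyanasundaram and G.~Schnitger. The probabilistic communication complexity of set intersection. \emph{SIAM Journal on Discrete Mathematics}, 5(4), 1992.

\bibitem{LS11} R.~Lavi and C.~Swamy. Truthful and near-optimal mechanism design via linear programming. \emph{Journal of the ACM}, 58(6), 2011.

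\bibitem{LOS02} D.~Lehmann, L.~I. O'Callaghan, and Y.~Shoham. Truth revelation in approximately efficient combinatorial auctions. \emph{Journal of the ACM}, 49(5), 2002.

\bibitem{Li26} Y.~Li. Sharp bounds for truthful-in-expectation scheduling. arXiv:2611.05134, 2026.

\bibitem{Nis02} N.~Nisan. The communication complexity of approximate set packing and covering. In \emph{ICALP}, 2002.

\bibitem{NR01} N.~Nisan and A.~Ronen. Algorithmic mechanism design. \emph{Games and Economic Behavior}, 35, 2001.

\bibitem{NS06} N.~Nisan and I.~Segal. The communication requirements of efficient allocations and supporting prices. \emph{Journal of Economic Theory}, 129(1), 2006.

\bibitem{PSS08} C.~Papadimitriou, M.~Schapira, and Y.~Singer. On the hardness of being truthful. In \emph{FOCS}, 2008.

\bibitem{Qiu26} F.~V. Qiu. The hardness of dominant strategy mechanism design, revisited. arXiv:2610.06773, 2026.

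\bibitem{QWZ25} F.~V. Qiu, S.~M. Weinberg, and Q.~Zhang. The communication complexity of combinatorial auctions with additional succinct bidders. arXiv:2512.06585, 2025.

\bibitem{Raz92} A.~A. Razborov. On the distributional complexity of disjointness. \emph{Theoretical Computer Science}, 106(2), 1992.

\bibitem{RTWZ24} S.~Ron, C.~Thomas, S.~M. Weinberg, and Q.~Zhang. Communication separations for truthful auctions: Breaking the two-player barrier. In \emph{FOCS}, 2024. arXiv:2409.08241.

\bibitem{RTV17} T.~Roughgarden, I.~Talgam-Cohen, and J.~Vondr\'ak. When are welfare guarantees robust? In \emph{APPROX}, 2017.

\bibitem{RST21} A.~Rubinstein, R.~R. Saxena, C.~Thomas, S.~M. Weinberg, and J.~Zhao. Exponential communication separations between notions of selfishness. In \emph{STOC}, 2021.

\bibitem{Vic61} W.~Vickrey. Counterspeculation, auctions, and competitive sealed tenders. \emph{Journal of Finance}, 16(1), 1961.

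\bibitem{WXZ26} W.~Wang, C.~Xu, and Y.~Zhang. Tight analysis of randomized truthful scheduling: An $(m+1)/2$ lower bound. arXiv:2611.05142, 2026.

\end{thebibliography}

\end{document}
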